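\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[width=16.00cm, height=24.00cm]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{hyperref}

\title{Discrepancy of dilated integer sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ej}[teo]{Example}
\newtheorem{obs}[teo]{Remark}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\def\cJ{\mathcal{J}}
\def\bT{\mathbf{T}}
\def\fm{\mathfrak{m}}
\def\eps{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
Let $(a_n)_n$ be a strictly increasing sequence of positive integers and let $\Delta_N(\alpha)$ be the unnormalised discrepancy of $a_1\alpha,\ldots,a_N\alpha$ modulo one. In 1981 R.~C.~Baker proved that $\Delta_N(\alpha)\ll\sqrt N(\log N)^{3/2+\eps}$ for almost every $\alpha$, and Berkes and Philipp later showed that the exponent of the logarithm cannot be lowered below $1/2$. We prove that $1/2$ is the right exponent for sequences of polynomial growth, and more generally whenever $\log\log a_N=(\log N)^{o(1)}$. For sequences of arbitrary growth we lower Baker's exponent from $3/2$ to $1$.\\
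The proof combines estimates for the powers of translations of the zeta function in Hardy spaces of Dirichlet series with an amplification principle for dilations of the torus.
\end{abstract}

\footnotetext[0]{\textit{Keywords:} discrepancy, uniform distribution, Dirichlet series, Hardy space, GCD sum\\
\textit{2020 Mathematics subject classification:} Primary: 11K38 Secondary: 11J83, 30B50, 42A61}

\section{Introduction}

Given a strictly increasing sequence $(a_n)_n$ of positive integers and a point $\alpha$ of $\T=\mathbb R/\Z$, the discrepancy of the first $N$ dilates is
\[
\Delta_N(\alpha)=\sup_I\Big|\#\{n\le N\colon a_n\alpha\in I\}-N|I|\Big|\,,
\]
where $I$ runs over the half-open arcs of $\T$. Weyl \cite{weyl} proved in 1916 that $\Delta_N(\alpha)=o(N)$ for almost every $\alpha$. Around 1950 Erd\H{o}s and Koksma \cite{erdoskoksma} and Cassels \cite{cassels} made this quantitative, showing that
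\begin{equation}\label{exponent}
\Delta_N(\alpha)\ll_{\alpha,\eps}\sqrt N\,(\log N)^{\gamma+\eps}\quad\text{for almost every $\alpha$ and every $\eps>0$}
\end{equation}
holds with $\gamma=5/2$. In 1981 Baker \cite{baker} used the Carleson--Hunt theorem to reach $\gamma=3/2$. Erd\H{o}s \cite{erdos} had suggested that a power of $\log\log N$ might suffice, but Berkes and Philipp \cite{berkesphilipp} built a sequence for which \eqref{exponent} fails for every $\gamma<1/2$. Finding the optimal exponent is a long-standing question of metric number theory (see \cite{harman,survey} for background). To our knowledge neither end of the interval $[1/2,3/2]$ has moved since, even for the class of sequences of polynomial growth.\\

The situation is much better for one \emph{fixed} arc. After work of G\'al \cite{gal} and of Aistleitner, Berkes and Seip \cite{abs} on GCD sums, Lewko and Radziwi{\l\l} \cite{lewko} bounded the error in that case by $\sqrt{N\log N}(\log\log N)^{3/2+\eps}$ almost everywhere. The difficulty with $\Delta_N$ is that the worst arc depends on $\alpha$, so orthogonality in $\alpha$ cannot be used directly. Our aim is to overcome this. We show in Theorem~\ref{main} that, for almost every $\alpha$,
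\begin{equation}\label{intro1}
\Delta_N(\alpha)\ll_{\alpha,\eps}\sqrt{N\log N}\,(\log\log N)^{3/2+\eps}
\end{equation}
whenever $\log a_N\le(\log N)^{O(1)}$. Example~\ref{sharp} gives a sequence with $a_N\ll N\log N$ for which the factor $\sqrt{N\log N}$ is needed. This settles the question for sequences of polynomial growth: the optimal exponent is $1/2$. Without any growth assumption we obtain
\begin{equation}\label{intro2}
\Delta_N(\alpha)\ll_{\alpha,\eps}\sqrt N\,\log N\,(\log\log N)^{2+\eps}\,.
\end{equation}
For unrestricted sequences, then, we improve Baker's theorem but do not close the gap. The optimal exponent now lies in $[1/2,1]$.\\

Our starting point is the idea behind the Hardy space of translated Dirichlet series of Fern\'andez Vidal, Galicer, Mereb and Sevilla-Peris \cite{translated}. An arbitrarily small translation of $\zeta(s+1/2)$ belongs to every Hardy space $\mathcal H^{2k}$, and the norms of its powers can be estimated by treating small and large primes separately. In Section~\ref{sect:zeta} we draw two consequences for products of Dirichlet polynomials. Such moment bounds were applied to GCD sums in \cite{lewko}, and later by Bloom and Walker \cite{bloomwalker}; the estimates of that section are not new.\\
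Section~\ref{sect:amplify} contains the main tool. If an average of dilations by primes of size $P$ has large maxima, then so does its $k$-th power, with a loss that is only exponential in $k$. The idea of gluing frequencies attached to different primes by the Chinese remainder theorem comes from the work of Matom\"aki, Radziwi{\l\l} and Tao \cite{mrt} on Fourier uniformity. That of lifting them repeatedly with little loss is due to Walsh \cite{walsh1,walsh2}. We prove the version that we need from scratch, as a log-convexity inequality. In Section~\ref{sect:bilinear} we choose $k$ so that $P^k$ is a large power of $N$. At that scale the supremum over arcs can be controlled by multiplicative energies, to which Section~\ref{sect:zeta} applies. The bounds \eqref{intro1} and \eqref{intro2} are deduced in Section~\ref{sect:discrepancy}.\\

We close with some notation. We write $e(x)=e^{2\pi ix}$, and $\Vert x\Vert$ is the distance from $x$ to the nearest integer. Norms of functions always carry a subscript, and $\T$ carries its normalised Lebesgue measure. The letter $p$, with or without decorations, denotes a prime. Implied constants are absolute unless indicated otherwise.

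\section{Translations of the zeta function}\label{sect:zeta}

The norm of a Dirichlet polynomial $F=\sum b_nn^{-s}$ in the Hardy space $\mathcal H^r$ is
\[
\Vert F\Vert_r=\lim_{T\to\infty}\Big(\frac1{2T}\int_{-T}^T|F(it)|^r\,dt\Big)^{1/r}\,.
\]
In particular $\Vert F\Vert_2^2=\sum|b_n|^2$. If $F$ has at most $L$ non-zero coefficients, then $|F(it)|\le\sqrt L\,\Vert F\Vert_2$. H\"older's inequality therefore gives
\begin{equation}\label{holder}
\Vert ZF\Vert_2\le\Vert Z\Vert_{2k}\Vert F\Vert_{2k/(k-1)}\le L^{1/(2k)}\Vert Z\Vert_{2k}\Vert F\Vert_2
\end{equation}
for every Dirichlet polynomial $Z$ and every integer $k\ge2$. We take for $Z$ a piece of a translation of $\zeta$.

\begin{lem}\label{powers}
Let $\cB\subseteq\N$ be finite, $\sigma>1/2$ and $Z=\sum_{h\in\cB}h^{-\sigma}h^{-s}$. For every $k\in\N$ and $y\ge1$,
\[
\Vert Z\Vert_{2k}\le\prod_{p\le y}(1-p^{-\sigma})^{-1}\prod_{p>y}(1-p^{-2\sigma})^{-k/2}\,.
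\]
\end{lem}
\begin{proof}
Let $d_k(n)$ be the coefficients of $\zeta^k$. Then
\[
\Vert Z\Vert_{2k}^{2k}=\Vert Z^k\Vert_2^2\le\sum_nd_k(n)^2n^{-2\sigma}=\prod_p\sum_{j\ge0}d_k(p^j)^2p^{-2j\sigma}\,.
\]
Each factor is at most $\big(\sum_jd_k(p^j)p^{-j\sigma}\big)^2=(1-p^{-\sigma})^{-2k}$. Moreover $d_k(p^j)=\prod_{i=0}^{j-1}\frac{k+i}{1+i}$ and $(k+i)^2\le(k^2+i)(1+i)$, so $d_k(p^j)^2\le d_{k^2}(p^j)$. Hence each factor is also at most $(1-p^{-2\sigma})^{-k^2}$. We use the first bound for $p\le y$ and the second for $p>y$.
\end{proof}

\begin{prop}\label{energy}
Let $E\subseteq\N$ be finite, $M\in\N$ and let $k\ge2$ be an integer. The equation $mb=m'b'$ has at most $5^kM^{5/4}|E|^{1+1/k}$ solutions with $1\le m,m'\le M$ and $b,b'\in E$.
\end{prop}
\begin{proof}
Put $F=\sum_{b\in E}b^{-s}$ and $Z=\sum_{m\le M}m^{-5/8}m^{-s}$. Comparing coefficients, the number of solutions is at most $M^{5/4}\Vert ZF\Vert_2^2$. Lemma~\ref{powers} with $y=1$ gives $\Vert Z\Vert_{2k}^2\le\zeta(5/4)^k\le5^k$, and \eqref{holder} finishes the proof.
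\end{proof}

The second consequence is a form of G\'al's theorem (compare \cite{lewko}).

\begin{prop}\label{galbound}
Let $g$ be a trigonometric polynomial with mean zero and degree at most $L$, where $L\ge16$. For every finite $\cB\subseteq\N$,
\[
\Big\Vert\sum_{h\in\cB}\frac{g(h\,\cdot)}h\Big\Vert_{L^2(\T)}\ll(\log\log L)\,\Vert g\Vert_{L^2(\T)}\,.
\]
\end{prop}
\begin{proof}
Treating positive and negative frequencies separately, we may assume that $g(\alpha)=\sum_{n=1}^Lb_ne(n\alpha)$. By Parseval's identity the left-hand side equals $\Vert ZF\Vert_2$, with $F=\sum b_nn^{-s}$ and $Z=\sum_{h\in\cB}h^{-1}h^{-s}$. Take $k=y=\lceil\log L\rceil$. Since $\prod_{n>k}(1-n^{-2})^{-1}=1+1/k$, Lemma~\ref{powers} and Mertens' theorem give $\Vert Z\Vert_{2k}\ll\log k$. Now apply \eqref{holder}.
\end{proof}

\section{Iterated dilations on the torus}\label{sect:amplify}

In this section $P$ is an integer larger than a suitable absolute constant, $\cP$ is the set of primes in $(P,2P]$ and $K=|\cP|$. By the prime number theorem, $P/(3\log P)\le K\le P$. We fix a prime $Q>2P$, put $X=\{j/Q\colon0\le j<Q\}\subseteq\T$ and write $\E$ for the average over $\alpha\in X$. Each $p\in\cP$ permutes $X$, so the operators
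\[
T_p\psi(\alpha,t)=\psi(p\alpha,pt)
\]
are isometries of $L^2(X\times\T)$. Our aim is to prove the following result on their average $\bT=\frac1K\sum_{p\in\cP}T_p$.

\begin{teo}\label{amplify}
Let $M\ge P^4$ be an integer and let $\psi\colon X\times\T\to[0,1]$. Suppose that each $\psi(\alpha,\cdot)$ is a trigonometric polynomial of degree at most $M$ and integral at most $1/M$, and put
\[
\sigma_j=\E\max_{t\in\T}\bT^j\psi(\alpha,t)\,.
\]
Let $0<\eta\le1$ and $k\in\N$ satisfy $(\eta/60)^{2k}\ge K^{-1/100}$. If $\sigma_1\ge\eta$, then $\sigma_k\ge(\eta/60)^{2k}$.
\end{teo}

We need two lemmas. The first one is an approximate Chinese remainder theorem.

\begin{lem}\label{crt}
Let $p_1,\ldots,p_r\in\cP$ be distinct, with $2\le r\le4$, and let $0<\delta\le50P^{-4}$. If $z_1,\ldots,z_r\in\T$ have sum zero and $\Vert p_iz_i\Vert\le\delta$ for every $i$, then $\Vert z_i\Vert\le\delta/P$ for every $i$.
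\end{lem}
\begin{proof}
Write $z_i=j_i/p_i+\eps_i$ with $j_i\in\Z$ and $|\eps_i|\le\delta/P$. Then
\[
\Big\Vert\sum_i\frac{j_i}{p_i}\Big\Vert\le200P^{-5}<(2P)^{-4}\le\frac1{p_1\cdots p_r}\,.
\]
Hence $\sum_ij_i/p_i$ is an integer, which forces $p_i\mid j_i$ for every $i$.
\end{proof}

Taking $z_1=z$ and $z_2=-z$ we see that, for distinct $p,p'\in\cP$ and $\delta$ as above,
\begin{equation}\label{two}
\Vert pz\Vert\le\delta\ \text{ and }\ \Vert p'z\Vert\le\delta\quad\Longrightarrow\quad\Vert z\Vert\le\delta/P\,.
\end{equation}
For a Borel function $\phi\colon\T\to[0,1]$ and $H\ge2$ we define
\[
\phi^{[H]}(x)=\sup_{\Vert x'-x\Vert<1/H}\phi(x')\qquad\text{and}\qquad\fm_H(\phi)=H\int_\T\phi^{[H]}\,.
\]
We think of $\fm_H(\phi)$ as the mass of $\phi$ at resolution $1/H$. The next lemma says that the correlations in an average of dilations are carried by a part of controlled mass.

\begin{lem}\label{clusters}
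Let $H\ge P^4$ and $1\le\Gamma\le K^{1/100}$. For $p\in\cP$ let $\phi_p\colon\T\to[0,1]$ be a Borel function with $\fm_H(\phi_p)\le\Gamma$, and put
\[
U(y)=\frac1K\sum_{p\in\cP}\phi_p(py)\,,\qquad U_2(y)=\frac1{K^2}\sum_{\substack{p,p'\in\cP\\p\ne p'}}\phi_p(py)\phi_{p'}(p'y)\,.
\]
Then there is a closed set $G\subseteq\T$ such that
\[
\fm_{2PH}(U1_G)\le3\Gamma\qquad\text{and}\qquad2PH\int_{\T\setminus G}U_2\le K^{-1/10}\,.
\]
\end{lem}
\begin{proof}
Let $\mu$ be the measure on $\cP\times\T$ given on $\{p\}\times\T$ by $\frac HK\phi_p^{[H]}(x)\,dx$. Each of these fibres has measure at most $\Gamma/K$, so the total measure is at most $\Gamma$. Put $\theta=K^{-1/4}$ and
\[
C(y)=\{(p,x)\colon\Vert py-x\Vert\le5/H\}\,,\qquad G=\{y\in\T\colon\mu(C(y))\ge\theta\}\,.
\]
The set $G$ is closed because $\mu(C(y))$ is continuous in $y$.

\medskip\noindent\emph{Covering $G$.} Suppose that $y_1,\ldots,y_L\in G$ are at mutual distances greater than $10/(PH)$. By \eqref{two}, for $i\ne l$ the set $C(y_i)\cap C(y_l)$ lies in a single fibre. Therefore
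\[
\Gamma\ge L\theta-\binom L2\frac\Gamma K\,.
\]
This is impossible for $L=\lceil2\Gamma/\theta\rceil$, since then $\binom L2<K$. So we may fix a maximal family of this kind, and it has $L\le2K^{13/50}$ points. Let $G^+$ be the union of the closed arcs of radius $11/(PH)$ centred at them. By maximality $G^+$ contains the $1/(2PH)$-neighbourhood of $G$, and hence
\begin{equation}\label{majorant}
(U1_G)^{[2PH]}(y)\le1_{G^+}(y)\,\frac1K\sum_{p\in\cP}\phi_p^{[H]}(py)\,.
\end{equation}

\medskip\noindent\emph{The mass of $U1_G$.} Call $p\in\cP$ exceptional if there are $i,l$ with
\[
\Vert p(y_i-y_l)\Vert\le44/H\qquad\text{and}\qquad\Vert y_i-y_l\Vert>44/(PH)\,.
\]
By \eqref{two} there are at most $L^2$ exceptional primes. For any other $p$ the map $y\mapsto py$ is injective on $G^+$. Indeed, suppose that $py=py'$, with $y$ in the arc centred at $y_i$ and $y'$ in the arc centred at $y_l$. Then $\Vert p(y_i-y_l)\Vert\le44/H$, so $\Vert y-y'\Vert\le66/(PH)<1/p$, and $y=y'$. Thus
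\[
\int_{G^+}\phi_p^{[H]}(py)\,dy\le\frac1p\int_\T\phi_p^{[H]}\le\frac\Gamma{PH}
\]
if $p$ is not exceptional. For exceptional $p$ we bound this integral by $|G^+|\le22L/(PH)$. Now \eqref{majorant} gives $\fm_{2PH}(U1_G)\le2\Gamma+44L^3/K\le3\Gamma$.

\medskip\noindent\emph{The correlations outside $G$.} For $v=(p,x)$ put $I(v)=\{y\colon\Vert py-x\Vert<1/H\}$. Let $\mathcal E$ be the set of pairs $(v,v')$ that lie in different fibres and satisfy $I(v)\cap I(v')\not\subseteq G$. This set is open and symmetric. From the definition of $\phi_p^{[H]}$ we have
\[
\frac1K\phi_p(py)\le\frac12\,\mu\big\{v\in\{p\}\times\T\colon y\in I(v)\big\}\,.
\]
If $v$ and $v'$ lie in different fibres, then $I(v)\cap I(v')$ has diameter at most $2/(PH)$ by \eqref{two}, and so measure at most $4/(PH)$. Fubini's theorem yields
\begin{equation}\label{light}
\int_{\T\setminus G}U_2\le\frac{\mu^{\otimes2}(\mathcal E)}{PH}\,.
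\end{equation}
Let $\mathcal C$ be the set of $4$-cycles $(v_1,v_2,v_3,v_4)$ in the graph $\mathcal E$, and write $v_i=(p_i,x_i)$, with indices modulo $4$. Two applications of the Cauchy--Schwarz inequality give
\[
\mu^{\otimes2}(\mathcal E)^4\le\Gamma^4\mu^{\otimes4}(\mathcal C)\,.
\]
The cycles with a repeated prime have measure at most $6\Gamma^4/K$. To bound the others, fix $(v_1,v_2)\in\mathcal E$ and a point $w_1\in I(v_1)\cap I(v_2)$ outside $G$. Given $v_3,v_4$ that complete a cycle with four distinct primes, choose $w_i\in I(v_i)\cap I(v_{i+1})$ for $i=2,3,4$. The differences $z_i=w_i-w_{i-1}$ have sum zero and satisfy $\Vert p_iz_i\Vert\le2/H$. By Lemma~\ref{crt}, both $w_2$ and $w_4$ are within $2/(PH)$ of $w_1$. It follows that $v_3,v_4\in C(w_1)$, and this set has measure less than $\theta$. Hence
\[
\mu^{\otimes4}(\mathcal C)\le\Gamma^2\theta^2+6\Gamma^4/K\le7\Gamma^4K^{-1/2}\,.
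\]
We conclude that $\mu^{\otimes2}(\mathcal E)\le2\Gamma^2K^{-1/8}\le\frac12K^{-1/10}$, and \eqref{light} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amplify}]
Put $H_j=(2P)^jM$, $\Gamma_j=14\cdot3^j$, $\rho=\eta^2/60$ and $\delta=K^{-1/10}$. The hypothesis on $k$ implies
\begin{equation}\label{parameters}
\Gamma_k\le K^{1/100}\,,\qquad\delta\le\eta^2/3600\,,\qquad2k\delta\le\rho^k\,.
\end{equation}
For $\phi=\psi(\alpha,\cdot)$ we have $\phi^{[M]}(x)\le\phi(x)+\int_{x-1/M}^{x+1/M}|\phi'|$. Bernstein's inequality $\int|\phi'|\le2\pi M\int\phi$ then gives $\fm_M(\phi)\le1+4\pi\le\Gamma_0$.

We set $\psi_0=\psi$ and define $\psi_1,\ldots,\psi_k$ recursively. Given $\psi_j$ and $\alpha\in X$, we apply Lemma~\ref{clusters} with $H=H_j$, $\Gamma=\Gamma_j$ and $\phi_p=\psi_j(p\alpha,\cdot)$, and put $\psi_{j+1}(\alpha,\cdot)=U1_G$. In this way $\psi_{j+1}$ is $\bT\psi_j$ multiplied by an indicator function, and
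\begin{equation}\label{truncated}
0\le\psi_j\le\bT^j\psi\le1\,,\qquad\fm_{H_j}\big(\psi_j(\alpha,\cdot)\big)\le\Gamma_j\quad\text{for every }\alpha\in X\,.
\end{equation}
Define
\[
\nu_j=H_j\Vert\psi_j\Vert_2^2\qquad\text{and}\qquad\omega_j=\frac1{K^2}\sum_{p\ne p'}\langle T_p\psi_j,T_{p'}\psi_j\rangle\,.
\]
Since $U^2\ge U_2$, the lemma gives
\begin{equation}\label{forward}
\nu_{j+1}\ge H_{j+1}\omega_j-\delta\,.
\end{equation}

Clearly $\nu_0\le1$. To estimate $\nu_1$, fix $\alpha$ and note that $U=\bT\psi(\alpha,\cdot)$ is a non-negative trigonometric polynomial of degree at most $H_1$. By Bernstein's inequality it is at least half its maximum on an arc of length $1/(2\pi H_1)$. We also have $U_2\ge\max\{0,U^2-1/K\}$. Integrating over that arc and averaging in $\alpha$, we obtain from \eqref{forward} and \eqref{parameters}
\begin{equation}\label{start}
\nu_1\ge\frac1{2\pi}\Big(\frac{\sigma_1^2}4-\frac1K\Big)-\delta\ge2\rho\,.
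\end{equation}

Next we show that $(\nu_j)_j$ is almost log-convex. The adjoint of $T_p$ is
\[
T_p^*\phi(\alpha,t)=\frac1p\sum_{py=t}\phi(p^{-1}\alpha,y)\,,
\]
where $p^{-1}\alpha$ is computed in $X$. If $p\ne p'$, then multiplication by $p'$ maps the solutions of $py=t$ bijectively onto those of $py=p't$. Hence $T_{p'}T_p^*=T_p^*T_{p'}$, and so
\[
\langle T_p^*\psi_j,T_{p'}^*\psi_j\rangle=\langle T_{p'}\psi_j,T_p\psi_j\rangle\,.
\]
The solutions of $py=t$ are at least $2/H_j$ apart, so \eqref{truncated} gives $0\le T_p^*\psi_j\le\Gamma_j/P$. The mean of $T_p^*\psi_j$ equals that of $\psi_j$, which is at most $\Gamma_j/H_j$. Thus $\Vert T_p^*\psi_j\Vert_2^2\le\Gamma_j^2/(PH_j)$, and \eqref{forward} yields
\[
H_{j+1}\Vert\bT^*\psi_j\Vert_2^2\le H_{j+1}\omega_j+\frac{2\Gamma_j^2}K\le\nu_{j+1}+2\delta\,.
\]
On the other hand, for $j\ge1$,
\[
\Vert\psi_j\Vert_2^2=\langle\psi_j,\bT\psi_{j-1}\rangle\le\Vert\bT^*\psi_j\Vert_2\Vert\psi_{j-1}\Vert_2\,.
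\]
As $H_j^2=H_{j-1}H_{j+1}$, we arrive at
\[
\nu_j^2\le\nu_{j-1}(\nu_{j+1}+2\delta)\qquad(1\le j<k)\,.
\]

It follows by induction that
\[
\nu_j\ge\rho^j\qquad\text{and}\qquad\frac{\nu_j}{\nu_{j-1}}\ge\Big(2-\frac{j-1}k\Big)\rho\qquad(1\le j\le k)\,.
\]
Indeed, the case $j=1$ is \eqref{start} together with $0<\nu_0\le1$. In passing from $j$ to $j+1$ the quotient drops by at most $2\delta/\nu_j\le2\delta\rho^{1-k}\le\rho/k$, by \eqref{parameters}. Finally, \eqref{truncated} gives $\nu_k\le\Gamma_k\sigma_k$, so that $\sigma_k\ge(\rho/42)^k\ge(\eta/60)^{2k}$.
\end{proof}

\section{Bilinear sums}\label{sect:bilinear}

We now bring together the two previous sections. Let $N$ be large and let $\cJ$ be a family of at most $N^{3/4}$ pairwise disjoint sets of integers, whose union has at most $N$ elements. For $J\in\cJ$ we write $S_J(\alpha)=\sum_{a\in J}e(a\alpha)$. Given a positive integer $M\le N^3$ and coefficients $|c_m|\le1$, we consider
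\begin{equation}\label{Psi}
\Psi(\alpha,t)=\frac1N\sum_{J\in\cJ}\Big|\frac1M\sum_{m=1}^Mc_mS_J(m\alpha)e(mt)\Big|^2\,.
\end{equation}
We keep the notation $\cP$ and $K$ of Section~\ref{sect:amplify}. The following estimate does not depend on the size of the integers in the sets $J$.

\begin{teo}\label{bilinear}
Let $N$ be sufficiently large. If $\log P\ge500\sqrt{\log N\log\log N}$ and $P^4\le M\le N^3$, then
\[
\int_\T\max_{t\in\T}\frac1K\sum_{p\in\cP}\Psi(p\alpha,pt)^{1/2}\,d\alpha\le3(\log N)^{-6}\,.
\]
\end{teo}

We begin with the case in which $p$ is replaced by a very large multiplier.

\begin{lem}\label{long}
For all integers $R\ge N^{30}$ and $k\ge2$,
\[
\int_\T\max_{t\in\T}\frac1R\sum_{n=1}^R\Psi(n\alpha,nt)\,d\alpha\ll N^{-1/4}+5^kN^{1/k}M^{-3/4}\,.
\]
\end{lem}
\begin{proof}
Consider the quadruples $(m,m',a,a')$ with $1\le m,m'\le M$ and with $a,a'$ in a common member of $\cJ$. There are at most $N^8$ of them. To each one we attach the integers $u=ma-m'a'$ and $d=m-m'$. Since $\Psi\ge0$, we may majorise the indicator of $[1,R]$ by $2\max\{0,1-|n|/(2R)\}$. Expanding the square and using the standard bound for the Fej\'er kernel, we get
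\begin{equation}\label{fejer}
\frac1R\sum_{n=1}^R\Psi(n\alpha,nt)\le\frac4{NM^2}\sum_{(m,m',a,a')}\min\Big\{1,\frac1{R^2\Vert u\alpha+dt\Vert^2}\Big\}\,.
\end{equation}
Call a quadruple close if $\Vert u\alpha+dt\Vert\le N^{-23}$. The quadruples that are not close contribute $O(N^{-6})$ to \eqref{fejer}.

Let $\mathcal W$ be the set of non-zero integers of the form $u$ or $u_1d_2-u_2d_1$, where $u$, $(u_1,d_1)$ and $(u_2,d_2)$ come from quadruples. It has at most $2N^{16}$ elements. So the set of those $\alpha$ with $\Vert w\alpha\Vert\le2N^{-20}$ for some $w\in\mathcal W$ has measure at most $8N^{-4}$. Because $\Psi\le N$, this set contributes $O(N^{-3})$ to the integral.

Take now any other $\alpha$ and any $t$. A close quadruple with $d=0$ must have $u=0$. For two close quadruples,
\[
\Vert(u_1d_2-u_2d_1)\alpha\Vert=\Vert d_2(u_1\alpha+d_1t)-d_1(u_2\alpha+d_2t)\Vert\le2N^{-20}\,,
\]
and hence $u_1d_2=u_2d_1$. Consequently there is a rational number $b$, depending on $\alpha$ and $t$, such that every close quadruple satisfies $u=bd$, that is,
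\[
m(a-b)=m'(a'-b)\,.
\]
For a given $J$, this equation has at most $M^2$ solutions with $a=a'=b$. In the remaining solutions $a-b$ and $a'-b$ are non-zero and have the same sign. Clearing the denominator of $b$ and applying Proposition~\ref{energy} to each sign, we find at most $5^kM^{5/4}N^{1/k}|J|$ of them. We sum over $J$ and insert the result in \eqref{fejer}. The resulting bound does not depend on $b$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bilinear}]
Put $\Lambda=(\log N)^6$, $\eta=(\log N)^{-24}$, $k=\lceil30\log N/\log P\rceil$ and $R=(2P)^k$. Note that $P\le N^{3/4}$ and $R\ge N^{30}$. Also $k\le31\log N/\log P$, so the hypothesis on $P$ gives
\begin{equation}\label{smallloss}
(\log N)^k\le P^{1/8000}\,.
\end{equation}
An integer is a product $p_1\cdots p_k$ of elements of $\cP$ in at most $k!$ ways, and
\[
\frac{k!\,R}{K^k}\le(6k\log P)^k\le(\log N)^{2k}\le P^{1/4000}\,.
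\]
Since $N^{-1/4}\le P^{-1/3}$, $N^{1/k}\le P^{1/30}$ and $M\ge P^4$, Lemma~\ref{long} and \eqref{smallloss} yield
\begin{equation}\label{top}
\int_\T\max_t\bT^k\Psi(\alpha,t)\,d\alpha\ll P^{1/4000}P^{-1/3}\,.
\end{equation}
Here $\bT$ acts on functions on $\T^2$ by the same formula as before.

Consider the function
\[
W(\alpha)=\frac1{NM}\sum_{J\in\cJ}\sum_{m=1}^M|S_J(m\alpha)|^2\,.
\]
Then $\int_\T W\le1$. The Cauchy--Schwarz inequality gives $\Psi(\alpha,t)\le W(\alpha)$, and Parseval's identity gives $\int_\T\Psi(\alpha,t)\,dt\le W(\alpha)/M$. Both $W$ and the integrand in \eqref{top} are continuous. Hence, for every sufficiently large prime $Q$, their averages over the set $X$ of Section~\ref{sect:amplify} satisfy
\[
\E W\le2\qquad\text{and}\qquad\E\max_t\bT^k\Psi(\alpha,t)\le P^{-1/4}\,.
\]
On $X\times\T$ define $\psi=\Lambda^{-2}\Psi\,1_{\{W\le\Lambda^2\}}$. This function satisfies the hypotheses of Theorem~\ref{amplify}, and $\sigma_k\le P^{-1/4}$. By \eqref{smallloss},
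\[
(\eta/60)^{2k}\ge(\log N)^{-50k}\ge P^{-1/160}\ge K^{-1/100}\,.
\]
If $\sigma_1\ge\eta$, that theorem would give $\sigma_k\ge P^{-1/160}$, which is a contradiction. So $\sigma_1<\eta$.

Finally, $\Psi^{1/2}\le\Lambda\psi^{1/2}+W/\Lambda$ on $X\times\T$. By the Cauchy--Schwarz inequality,
\[
\E\max_t\frac1K\sum_{p\in\cP}\Psi(p\alpha,pt)^{1/2}\le\Lambda\sigma_1^{1/2}+\frac2\Lambda\le3(\log N)^{-6}\,.
\]
The function being averaged is continuous in $\alpha$, and letting $Q\to\infty$ gives the claim.
\end{proof}

\section{The discrepancy of dilated sequences}\label{sect:discrepancy}

We fix a strictly increasing sequence $(a_n)_n$ of positive integers and write
\[
S_n(\alpha)=\sum_{j=1}^ne(a_j\alpha)\,,\qquad\ell_N=\sqrt{\log N}\,(\log\log N)^{3/2}\,.
\]
Our main result is the following.

\begin{teo}\label{main}
For almost every $\alpha$ and every $\eps>0$ we have, as $N\to\infty$,
\[
\Delta_N(\alpha)\ll_{\alpha,\eps}\sqrt{N\log N}\,(\log\log N)^{1/2+\eps}\min\{\log\log a_{2N},\,\ell_N\}\,.
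\]
In particular, \eqref{intro2} always holds, and \eqref{intro1} holds if $\log a_N\le(\log N)^{O(1)}$.
\end{teo}

It follows from a maximal inequality. We recall that, by the Carleson--Hunt theorem \cite{carleson,hunt}, the maximal partial sum operator for Fourier series is bounded on $L^2(\T)$. Therefore
\begin{equation}\label{ch}
\Big\Vert\max_{n\le N}|S_n|\Big\Vert_{L^2(\T)}\ll\sqrt N\,.
\end{equation}

\begin{prop}\label{maximal}
There is an absolute constant $C$ such that, if $N$ is a sufficiently large power of $2$ and $\lambda\ge1$, then
\[
\max_{n\le N}\Delta_n(\alpha)\le C\sqrt N\,\big(\ell_N+\lambda\min\{\log\log a_N,\,\ell_N\}\big)
\]
outside a set of measure at most $C\big(\lambda^{-2}+(\log N)^{-3}\big)$.
\end{prop}
\begin{proof}
\emph{Reduction to exponential sums.} For $u\le v\le u+1$, the indicator of the arc $[u,v)$ minus its length equals $\{x-v\}-\{x-u\}$, where $\{\cdot\}$ is the fractional part. We use the classical expansion
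\[
\{x\}-\frac12=-\sum_{h=1}^{N^3}\frac{\sin2\pi hx}{\pi h}+O\Big(\min\Big\{1,\frac1{N^3\Vert x\Vert}\Big\}\Big)\,.
\]
Outside a set of $\alpha$ of measure at most $1/N$, the points $a_1\alpha,\ldots,a_N\alpha$ are $N^{-3}$-separated. The error terms at any translate of these points then add up to $O(\log N)$. For such $\alpha$ and all $n\le N$,
\begin{equation}\label{fourier}
\Delta_n(\alpha)\ll\log N+\max_t\Big|\sum_{h=1}^{N^3}\frac{S_n(h\alpha)e(ht)}h\Big|\,.
\end{equation}

\medskip\noindent\emph{Factorising $h$.} Let $P_0$ be the least power of $2$ with $\log P_0\ge500\sqrt{\log N\log\log N}$. Call a pair $(P,M)$ of powers of $2$ admissible if $P\ge P_0$, $M\ge P^4$ and $2PM\le N^3$. There are $O((\log N)^2)$ admissible pairs. For each of them, consider the products $h=pm$ where $p\in(P,2P]$ is prime and $m\in(M/2,M]$ has no prime factor in $(P_0,2P]$. In such a product, $p$ is the least prime factor of $h$ exceeding $P_0$. So no integer is obtained twice, even from different pairs. Let $\cB$ be the set of those $h\le N^3$ that are not obtained. We claim that
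\begin{equation}\label{remainder}
\sum_{h\in\cB}\frac1h\ll\ell_N\,.
\end{equation}
By Mertens' theorem, the integers with no prime factor above $P_0$ contribute $O(\log P_0)$. Write any other $h\in\cB$ as $pm$, with $p$ its least prime factor above $P_0$, and choose powers of $2$ with $P<p\le2P$ and $M/2<m\le M$. One of the following must occur.
\begin{enumerate}
\item The integer $m$ has a prime factor in $[p,2P]$. These $h$ contribute
\[
\ll\log N\sum_P\Big(\sum_{P<p\le2P}\frac1p\Big)^2\ll\log N\sum_P\frac1{(\log P)^2}\ll\frac{\log N}{\log P_0}\,.
\]
\item $M<P^4$. Then every prime factor of $m$ is at most $P_0$ or lies in $[p,p^4]$. These $h$ contribute
\[
\ll\log P_0\sum_{p\le N^3}\frac1p\ll\log P_0\log\log N\,.
\]
\item $2PM>N^3$. Then $N^3/4<h\le N^3$, and these $h$ contribute $O(1)$.
\end{enumerate}
This proves \eqref{remainder}.

\medskip\noindent\emph{The terms with $h\notin\cB$.} For $N^{1/4}\le2^i\le N$, let $\cJ_i$ be the partition of $\{a_1,\ldots,a_N\}$ into consecutive blocks of $2^i$ elements. By the binary expansion of $n$, the set $\{a_1,\ldots,a_n\}$ is a disjoint union of at most one block from each $\cJ_i$ and fewer than $2N^{1/4}$ further elements. For an admissible pair $(P,M)$, put $c_m=M/(2m)$ for the integers $m$ described above and $c_m=0$ otherwise. Let $\Psi_{P,M,i}$ be the function \eqref{Psi} built from these coefficients and $\cJ_i$. Since $1/p\le1/K$ for $p\in\cP$, we have for all $n\le N$
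\[
\max_t\Big|\sum_{\substack{h\le N^3\\h\notin\cB}}\frac{S_n(h\alpha)e(ht)}h\Big|\ll N^{1/4}\log N+\sqrt N\sum_{P,M,i}\max_t\frac1K\sum_{p\in\cP}\Psi_{P,M,i}(p\alpha,pt)^{1/2}\,,
\]
where $\cP$ and $K$ correspond to $P$. There are $O((\log N)^3)$ triples $(P,M,i)$, and Theorem~\ref{bilinear} applies to each of them. By Markov's inequality, the right-hand side is $O(\sqrt N)$ outside a set of measure $O((\log N)^{-3})$.

\medskip\noindent\emph{The terms with $h\in\cB$.} Let $g=\max_{n\le N}|S_n|$. The contribution of these terms to \eqref{fourier} is at most
\[
\sum_{h\in\cB}\frac{g(h\alpha)}h=\hat g(0)\sum_{h\in\cB}\frac1h+Y(\alpha)\,,\qquad\text{where}\quad Y(\alpha)=\sum_{h\in\cB}\frac{g(h\alpha)-\hat g(0)}h\,.
\]
By \eqref{ch} and \eqref{remainder}, both the constant term and $\Vert Y\Vert_{L^2(\T)}$ are $O(\sqrt N\ell_N)$.

We also have a second bound for $Y$. Put $L=Na_N$. The function $g$ is Lipschitz with constant $2\pi L$, so
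\[
\sum_{|j|>L}|\hat g(j)|^2\le(2\pi L)^{-2}\int_\T|g'|^2\le1\,.
\]
We apply Proposition~\ref{galbound} to the frequencies $0<|j|\le L$ of $g$, and the triangle inequality to the remaining ones. As $a_N\ge N$, this gives
\[
\Vert Y\Vert_{L^2(\T)}\ll\sqrt N\log\log L+\ell_N\ll\sqrt N\log\log a_N\,.
\]
Chebyshev's inequality, applied with the better of the two bounds for $Y$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It is enough to consider one fixed $\eps>0$. Apply Proposition~\ref{maximal} with $N=2^r$ and $\lambda=r^{1/2}(\log r)^{1/2+\eps}$. The measures of the exceptional sets are summable in $r$, so almost every $\alpha$ lies in only finitely many of them. Since $\log\log a_N\ge\log\log N$, the term $\ell_N$ is absorbed by the one containing $\lambda$. For a general $N$ we use the power of $2$ that lies in $[N,2N)$.
\end{proof}

It remains to see that the exponent $1/2$ is needed for sequences of polynomial growth. For unrestricted sequences this is the theorem of Berkes and Philipp \cite{berkesphilipp}. We give a short construction in which the growth is explicit.

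\begin{ej}\label{sharp}
There is a strictly increasing sequence of positive integers with $a_N\ll N\log N$ such that, for almost every $\alpha$,
\begin{equation}\label{lower}
\limsup_{N\to\infty}\frac{\Delta_N(\alpha)}{\sqrt{N\log N\log\log N}}>0\,.
\end{equation}
To see this, let $j_0$ be large and, for $j\ge j_0$, put $u_j=\lceil j\log j\rceil$ and $v_j=\lfloor2^j/u_j\rfloor$. Take independent random variables $\xi_{j,i}$, uniformly distributed on $\{0,1\}$, and define
\[
A_j=\big\{j(2^j+iu_j+l)+\xi_{j,i}\colon0\le i<v_j,\ 0\le l<u_j\big\}\,.
\]
This set lies in $[j2^j,j2^{j+1})$ and has between $2^{j-1}$ and $2^j$ elements. So the increasing enumeration $(a_n)_n$ of $\bigcup_jA_j$ satisfies $a_N\ll N\log N$.

Since $\sum_j1/u_j=\infty$, Khinchin's theorem (see \cite{harman}) shows that almost every $\alpha$ satisfies $\Vert j\alpha\Vert\le1/(6u_j)$ for infinitely many $j$. Fix such an $\alpha\ne0$ and such a $j$. The numbers
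\[
z_i=\sum_{l=0}^{u_j-1}e\big(j(2^j+iu_j+l)\alpha\big)
\]
then have modulus at least $u_j/2$, and
\[
\sum_{a\in A_j}e(a\alpha)=\frac{1+e(\alpha)}2\sum_iz_i+\frac{1-e(\alpha)}2\,Z\,,\qquad\text{where}\quad Z=\sum_i(-1)^{\xi_{j,i}}z_i\,.
\]
The fourth moment of $|Z|$ is at most three times the square of its second moment. By the Paley--Zygmund inequality, $|Z|^2\ge u_j^2v_j/8$ with probability at least $1/12$. As $Z$ is symmetric, it follows that
\[
\Big|\sum_{a\in A_j}e(a\alpha)\Big|\gg_\alpha\sqrt{2^j\,j\log j}
\]
with probability at least $1/24$. These events are independent for different $j$, so almost surely infinitely many of them occur. The sum on the left is a difference of two sums $S_N(\alpha)$ with $N\asymp2^j$, and $|S_N(\alpha)|\ll\Delta_N(\alpha)$ by Koksma's inequality. Thus, for almost every $\alpha$, \eqref{lower} holds almost surely. Fubini's theorem provides a choice of the $\xi_{j,i}$ for which it holds for almost every $\alpha$.
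\end{ej}

Theorem~\ref{main} and Example~\ref{sharp} together determine the optimal exponent.

\begin{cor}
The estimate \eqref{exponent} holds for all strictly increasing sequences of positive integers of polynomial growth if and only if $\gamma\ge1/2$. The same is true for the larger class of sequences with $\log\log a_N=(\log N)^{o(1)}$.
\end{cor}

\begin{obs}
The size of $a_N$ entered the argument only in the second bound for $Y$. In particular, Proposition~\ref{maximal} shows that the dilates of an arbitrary set of $N$ positive integers have discrepancy $O\big(\sqrt{N\log N}(\log\log N)^{3/2}\big)$ for $99\%$ of all $\alpha$. The additional factor of about $\sqrt{\log N}$ in \eqref{intro2} comes from the Borel--Cantelli lemma. It would disappear if one had $\Vert Y\Vert_{L^2(\T)}\le\sqrt N(\log N)^{o(1)}$ for every sequence, and we do not know whether this is the case.
\end{obs}

\end{document}
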